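\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\di}{\partial}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bw}{\mathbf w}
\newcommand{\CC}{\mathcal C}
\newcommand{\UU}{\mathcal U}

\begin{document}

\title[Universality of cascades]{Probabilistic Universality of Period-Doubling Cascades in Dissipative Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider analytic one-parameter families of embeddings of a ball in $\R^d$, $d\ge2$, which contract two-dimensional areas, however weakly. For almost every such family, and every parameter interval on which the entropy is not constant, we prove two statements. The number of period-doubling bifurcations of period at most $n$ grows at the rate of the maximal entropy. At all but an exponentially small proportion of them, the rescaled return map is exponentially close to the quadratic family. Each of these bifurcations starts a complete cascade governed by Feigenbaum's constant. In dimension two the cascade ends at a Cantor attractor which is probabilistically universal and rigid in the sense of Lyubich and Martens.
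\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Feigenbaum \cite{F} and Coullet and Tresser \cite{CT} discovered that the period-doubling cascades of unimodal maps all look alike on small scales. In dimension one this is now explained by the hyperbolicity of renormalization, see \cite{L}. The conjecture that the same laws govern dissipative systems of higher dimension has been confirmed in three situations.

The first is a neighborhood of the one-dimensional maps \cite{CEK}, \cite{GST}, \cite{CLM}. There Lyubich and Martens \cite{LM} showed that the Cantor attractor has the one-dimensional geometry almost everywhere, although not everywhere. They suggested that probabilistic universality could hold for all systems with a single non-contracting direction. The second consists of certain sequences of windows created by a generically unfolded quadratic homoclinic tangency \cite{PT}, \cite{PV}. The third is the recent non-perturbative theory of H\'enon-like maps \cite{CLPY}, \cite{Ya}, in which the return maps are assumed to have one fold and to satisfy regularity estimates.

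In each situation the shape of the return map is known in advance. A generic family which passes from order to chaos has infinitely many cascades \cite{YA}, \cite{SY}, and the results above do not say how many of them are universal. Yorke, Grebogi, Ott and Tedeschini-Lalli \cite{YGOT} predicted, on heuristic and numerical grounds, that most windows of high period are nearly exact copies of the quadratic bifurcation diagram. We prove a form of this prediction for almost every family, in every dimension, with no smallness or regularity assumption.

\medskip
Let $T=[0,1]$, and let $B\subset\R^d$, $d\ge 2$, be diffeomorphic to a closed ball. A {\it dissipative family} is a map $F(t,x)=F_t(x)$, real analytic near $T\times B$, such that each $F_t$ embeds $B$ into its interior and
$$\|\wedge^2DF_t\|<1\quad\text{on } B.$$
For $d=2$ this says that $|\det DF_t|<1$. An example is the H\'enon family with any Jacobian of modulus in $(0,1)$, over a parameter interval on which it has a trapping disk.

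We use the notion of ``almost every family'' of Kaloshin and Hunt \cite{KH}. Given any dissipative family $F$ and a sufficiently small $a>0$, let
\begin{equation}\label{brick}
F^\om(z)=F(z)+\sum_{\alpha}a^{|\alpha|+1}\om_\alpha z^\alpha,\qquad z=(t,x),
\end{equation}
where $\alpha$ runs over all multi-indices and the $\om_\alpha$ are independent and uniformly distributed in $[-1,1]^d$. The space of the $\om$ is denoted by $\Omega$.

A {\it flip} of period $n$ is a parameter $t$ together with an orbit of least period $n$ at which $DF_t^n$ has the eigenvalue $-1$.

\begin{defn}
A flip of period $n$ is {\it $\eps$-universal} if there are an affine change of parameter $t=t(c)$ and holomorphic coordinates $(\bx,\by,\bw)\in\C\times\C\times\C^{d-2}$ near a point of its orbit, depending holomorphically on $c$ and real on the reals, such that
\begin{equation}\label{window}
F^n_{t(c)}(\bx,\by,\bw)=(\bx^2+c+\eps_1,\ \bx,\ \eps_2),\qquad |\eps_1|,|\eps_2|\le\eps,
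\end{equation}
on the polydisk $|c|,|\bx|,|\by|,|\bw|<1/\eps$, and the flip lies within $\eps$ of $c=-\frac34$, $\bx=\by=-\frac12$, $\bw=0$.
\end{defn}

\begin{defn}
A family is {\it probabilistically universal} on a closed interval $J\subset T$ if there is $\theta<1$ such that, for all large $n$, the flips of period at most $n$ with $t\in J$ form a finite nonempty set in which the $\theta^n$-universal ones have proportion at least $1-\theta^n$.
\end{defn}

\begin{thm}[Probabilistic universality]\label{main}
For every dissipative family $F$ and almost every $\om$, the family $F^\om$ is probabilistically universal on every interval $J$ on which its topological entropy is not constant.
\end{thm}

\begin{thm}[Growth]\label{growth}
For the same $\om$ and $J$,
$$\lim_{n\to\infty}\frac1n\log\#\{\text{flips of period}\le n\text{ with }t\in J\}=\max_{t\in J}h_{\rm top}(F^\om_t).$$
\end{thm}

Theorem \ref{main} brings almost all bifurcations within reach of the perturbative theory.

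\begin{cor}\label{cascades}
For the same $\om$ and $J$, all but an exponentially small proportion of the flips of period at most $n$ start an infinite cascade of doublings of attracting cycles, at parameters $t_k\to t_\infty$ with
$$|t_k-t_\infty|^{1/k}\to1/\delta,\qquad \delta=4.669\ldots$$
If $d=2$, the Cantor attractor at $t_\infty$ is probabilistically universal and probabilistically rigid in the sense of \cite{LM}, and the Hausdorff dimension of its invariant measure is the universal one.
\end{cor}

These statements concern almost all cascades of almost all families. They do not decide whether a prescribed family, or a prescribed cascade such as the first one, is universal; see the Appendix.

\medskip
The main step is to show that almost all bifurcating orbits fold only once. We deduce this from Yomdin's theory, applied to the parameter and the phase variables together. The underlying principle, that entropy is produced only while tangent vectors grow, comes from Buzzi, Crovisier and Sarig \cite{BCS} and Burguet \cite{Bu2}. We also borrow the polynomial perturbations along orbits of \cite{KH}, a compression argument in the spirit of \cite{OW}, Shilnikov's boundary value problem \cite{Sh}, the rescaling of \cite{PT}, \cite{PV}, the use of B\'ezout's theorem in \cite{AM}, and the continuation of orbits in \cite{YA}.

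\section{Outline}

Let $h$ be the maximal entropy on $J$. There are about $e^{hn}$ distinguishable orbit segments of length $n$. We may discard any class of them which grows at a rate smaller than $h$. We use two time scales, $L=\lfloor\mu n\rfloor$ and $N$, with $L\ll N\ll n$.

\subsection{One fold}
Suppose that no infinitesimal change of the initial point or of the parameter which has remained small until time $j$ grows during the following $\ell$ steps. Then these steps produce little entropy, and such segments can be discarded. An orbit with multiplier $-1$ has a fold, at the time when its eigenvector is largest. To keep producing entropy after this fold, the segment has to use up the parameter direction. Nothing is then left to pay for a second fold. Hence the orbit, cut open at the right place, is uniformly hyperbolic with constants $e^{CL}$ (\S\ref{regular}).

\subsection{The fold is quadratic}
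The gap between the two ends of the cut orbit is a function $\Delta(u,t)$ of one phase variable and the parameter. If $\di_u^2\Delta$ and $\di_t\Delta$ exceed $e^{-N}$ in modulus, the return map rescales to \eqref{window} (\S\ref{windows}). To see that this is typical we perturb near one point of the orbit. An analytic perturbation cannot be localized, so this point must not be approached too closely by the points which influence $\Delta$. Orbits without such a point can be compressed, and are discarded (\S\ref{recurrence}). For the others a degenerate fold has probability at most $e^{CL-N}$ (\S\ref{nondeg}).

\subsection{Counting}
Almost surely an exponentially thin tube of segments contains only polynomially many flips (\S\ref{counting}). So the discarded classes contain few flips. On the other hand the orbits of a horseshoe of entropy close to $h$ must bifurcate when the entropy drops, which produces many flips (\S\ref{final}).

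\section{Preliminaries}

\subsection{Segments and variations}
We omit $\om$ from the notation when it is fixed. Let $\hat F(t,x)=(t,F_t(x))$. For small $a$ there are a complex neighborhood $\UU$ of $T\times B$ and constants $b<1<\Gamma$, independent of $\om$, with the following properties. On $\UU$ the map $F$ is holomorphic and uniformly bounded, $a|z|\le\frac12$, $\|\wedge^2D_xF\|\le b$ and $\|(D\hat F)^{\pm1}\|\le\Gamma$. Each $F_t|B$ is $\Gamma$-bi-Lipschitz, and its image is at a definite distance from $\di B$. With a cutoff we extend $\hat F$ to a smooth map of $\R^{d+1}$ whose derivatives are bounded uniformly in $\om$, the first one by $\Gamma$.

A {\it segment} of length $n$ is a sequence $(t,x_j)_{0\le j\le n}$ in $T\times B$ with $x_{j+1}=F_t(x_j)$. A point of period $n$ is identified with its segment of length $n$. A {\it $\rho$-tube} is a set of segments of diameter at most $\rho$ in the supremum metric.

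A {\it variation} of a segment is a sequence of vectors $\zeta_j=(\tau,\xi_j)$ with $\zeta_{j+1}=D\hat F(t,x_j)\zeta_j$. It is {\it vertical} if $\tau=0$. Two vertical variations satisfy
\begin{equation}\label{wedge}
|\xi_j\wedge\xi'_j|\le b^{j-i}|\xi_i\wedge\xi'_i|,\qquad i\le j .
\end{equation}
If $DF_t^n(x)$ has an eigenvalue of modulus at least $1$, then this eigenvalue is real and simple, and the others have modulus at most $b^n$.

A point $(t,x)$ of least period $n$ is {\it marginal} if $DF_t^n(x)$ has an eigenvalue $\lambda\in\{-1,2\}$. The value $2$ is needed only for the lower bound in Theorem \ref{growth}.

\subsection{Entropy}
By Ruelle's inequality and the contraction of areas, an ergodic measure of $F_t$ with positive entropy is hyperbolic. Katok's theorem \cite{K}, in the form given in \cite{ACW} for all dimensions, therefore provides horseshoes whose entropy is arbitrarily close to $h_{\rm top}(F_t)$, if this is positive. Horseshoes persist, and entropy is upper semicontinuous in the $C^\infty$ topology \cite{Yo}, \cite{N}. So $h_{\rm top}(F_t^\om)$ is continuous in $(\om,t)$. We write $h(\om,J)$ for its maximum over $t\in J$.

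We use two forms of Yomdin's theorem \cite{Yo}, \cite{Gr}, \cite{Bu1}. The first is usually stated with $r$ in place of $r+1$. It comes from the algebraic lemma applied to Taylor polynomials of $g$, and that lemma holds to any order.

\begin{lem}\label{onestep}
Given $r,k,p$ there is $A$ with the following property. If $g:[0,1]^k\to\R^p$ is $C^r$ and $\|D^rg\|\le D$, $D\ge1$, then $\{|g|\le1\}$ is covered by the images of at most $AD^{k/r}$ maps $\psi$ of the unit cube into itself, such that the derivatives of $\psi$ of orders $1,\dots,r+1$ are bounded by $1$ and $\|g\circ\psi\|_{C^r}\le A$.
\end{lem}

A {\it chart} of length $n$ and order $r$ is a map $\sigma:[0,1]^{d+1}\to\R^{d+1}$ such that the derivatives of orders $1,\dots,r$ of $\hat F^j\circ\sigma$, $0\le j\le n$, are bounded by $1$. The segments starting in the image of a chart are covered by $O(\rho^{-d-1})$ $\rho$-tubes, for any $\rho\le 1$.

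\begin{lem}\label{charts}
Given $\gamma>0$ and $r$, there are $C_\gamma$ and $\eps_\gamma>0$, independent of $\om$, $J$ and $n$, such that:
\begin{itemize}
\item[(a)] the initial points of the segments of length $n$ which are $\eps_\gamma$-close to a given sequence are covered by $C_\gamma e^{\gamma n}$ charts of length $n$ and order $r$;
\item[(b)] $J\times B$ is covered by $C_\gamma e^{(h(\om,J)+\gamma)n}$ such charts.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is Yomdin's theorem for Bowen balls, see \cite{Buz}; its constants depend only on bounds for the derivatives. For (b), the set $\{(\om,t):h_{\rm top}(F^\om_t)\le h'\}\times B$ is compact, and by the variational principle the skew product has entropy at most $h'$ on it. So it is covered by $O(e^{(h'+\gamma)n})$ Bowen balls of any fixed radius. Apply this to the finitely many relevant $h'\in\gamma\mathbb N$, use (a), and rename $\gamma$.
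\end{proof}

We say that a sequence of sets of segments of length $n$, $n\to\infty$, has {\it entropy at most $g$} if for every $\eps>0$ its sets are covered by $e^{gn+o(n)}$ $\eps$-tubes. By (a), for every $\gamma>0$ and all large $n$ they are then covered by $e^{(g+\gamma)n}$ tubes of diameter $e^{-\gamma'n}$, for some $\gamma'>0$.

\subsection{Overdetermined equations}
A {\it cell} in $\Omega$ is a product of closed intervals.

\begin{lem}\label{small}
Let $A\ge2$, let $Z\subset[-A,A]^p$ be compact and let $\CC$ be a cell. Let $\om'$ be a group of at most $A$ scalar coordinates in which the sides of $\CC$ are at least $1/A$. Suppose that $E:Z\times\CC\to\R^{p+1}$ and $\di_{\om'}E$ are continuous, and $A$-Lipschitz in $(z,\om')$. Consider the $\om\in\CC$ for which there is $z\in Z$ such that $|E|\le s$ and $\di_{\om'}E$ has a right inverse of norm at most $A$. They have relative measure at most $A^Cs$, where $C=C(p)$.
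\end{lem}

\begin{proof}
We may assume that $s\le A^{-C}$. Replace $z$ by a point of an $s$-dense subset of $Z$ with $O((A/s)^p)$ elements. Then $|E|\le2As$, and by the Cauchy--Binet formula one of the at most $A^{p+1}$ maximal minors of $\di_{\om'}E$ exceeds $A^{-O(1)}$ in modulus. Fix the new point, the minor, and all coordinates not involved in it. Cut the remaining $(p+1)$-dimensional box into $A^{O(1)}$ small boxes. If the minor is that large somewhere in a small box, then $E$ multiplies distances there by at least $A^{-O(1)}$. So the relevant set has measure at most $A^{O(1)}s^{p+1}$. Now sum over the choices.
\end{proof}

\subsection{The local theory}\label{local}
The following known facts are used only for Corollary \ref{cascades}. There is $\eps_*>0$ such that a family \eqref{window} with $\eps\le\eps_*$ has parameters $c_k\to c_\infty$ at which an attracting cycle of period $2^k$ doubles, starting with the flip near $-\frac34$, and $|c_k-c_\infty|^{1/k}\to1/\delta$. For $d=2$ the map at $c_\infty$ is an infinitely renormalizable, strongly dissipative H\'enon-like map.

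Indeed, the quadratic family crosses the stable manifold of the doubling fixed point transversally \cite{L}. This fixed point remains hyperbolic, with one unstable direction modulo changes of coordinates, among analytic maps of $\R^d$; see \cite{CEK}, \cite{CE}, and \cite[\S4]{CLM} for $d=2$. A transversal crossing is stable under perturbation. (In the coordinates $\by$, $\bx-\by^2-c$, $\bw$ the model family has the form used in \cite{CEK}.)

\section{Regular Orbits}\label{regular}

Fix $h_0>0$ and put
$$\chi=\frac{h_0}{2(d+1)},\qquad \kappa=\min\Big\{\frac\chi2,\ \log\frac1b\Big\},\qquad L=\lfloor\mu n\rfloor ,$$
where $\mu>0$ is small and will be fixed in \S\ref{nondeg}. The period $n$ is always large in terms of all constants. In this section and the next, $\om$ and $J$ are arbitrary subject to $h:=h(\om,J)\ge h_0$, and all segments have their parameter in $J$.

\begin{defn}
A time $j\le n-\ell$ is {\it $\ell$-idle} for a segment of length $n$ if every variation bounded by $1$ on $[0,j]$ is bounded by $e^{\chi\ell}$ on $[j,j+\ell]$.
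\end{defn}

\begin{lem}\label{idle}
If $\ell=\ell(n)\ge\mu'n$, then the segments with an $\ell$-idle time have entropy at most $h-h_0\mu'/2$.
\end{lem}

\begin{proof}
Given $\gamma,\eps>0$, we choose $r$ large, then $q$ large, then $\rho$ small. Fix one of the at most $n$ values of $j$, and call a point idle if $j$ is $\ell$-idle for its segment. Cover $J\times B$ by $C_\gamma e^{(h+\gamma)j}$ charts of length $j$ and order $r+1$. Cut each of them into cubes of side $\rho e^{-\chi\ell}$, and rescale these to the unit cube. If $\sigma$ is one of the new charts, then $\varphi=\hat F^j\circ\sigma$ satisfies:
\begin{itemize}
\item[(i)] the derivatives of $\varphi$ of orders $1,\dots,r+1$ are bounded by $\rho$;
\item[(ii)] $\|D(\hat F^i\circ\varphi)\|\le\rho$ at the idle points, for $0\le i\le\ell$.
\end{itemize}

Let $g=\rho^{-1}D(\hat F^q\circ\varphi)$. By (i) and the chain rule, $\|D^rg\|\le\Gamma^q+O_{q,r}(\rho)\le2\Gamma^q$. By (ii), $|g|\le1$ at the idle points. Cover these points by the maps $\psi$ of Lemma \ref{onestep}, and put $\varphi'=\hat F^q\circ\varphi\circ\psi$. Since $D\varphi'=\rho\,(g\circ\psi)D\psi$, a further subdivision into $O_r(1)$ cubes restores (i) for $\varphi'$. Since $\|D\psi\|\le1$, property (ii) holds for $\varphi'$ with $\ell-q$ in place of $\ell$. The number of maps has been multiplied by $O_r(\Gamma^{q(d+1)/r})$, which is at most $e^{\gamma q}$ if $r$ and $q$ are large.

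Repeat this $\lfloor\ell/q\rfloor$ times. Each final piece gives a tube of diameter $O(\Gamma^q\rho)\le\eps$ on $[0,j+\ell]$. Cover the times $[j+\ell,n]$ by Lemma \ref{charts}(b). The total number of $\eps$-tubes is
$$O\big(n\,e^{(h+\gamma)(n-\ell)}\,e^{(d+1)\chi\ell}\,e^{\gamma\ell}\big)=O\big(n\,e^{hn-h_0\ell/2+\gamma n}\big).\qedhere$$
\end{proof}

\begin{defn}
A point of period $n$ is {\it regular} if its segment has a nonzero vertical variation $\nu$ with
\begin{equation}\label{reg}
|\nu_j|\ge e^{\kappa(j-i)-L}\,|\nu_i|,\qquad 0\le i\le j\le n .
\end{equation}
\end{defn}

Nothing is required of the angle between $\nu_n$ and $\nu_0$. This is where the one fold sits.

\begin{prop}\label{onefold}
For small $\mu$ there is $\beta>0$, independent of $\om$ and $J$, and there are sets of segments of entropy at most $h-\beta$, such that every marginal orbit contains a regular point or a point of these sets.
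\end{prop}

\begin{proof}
Choose integers $K_0,K_1\ge1$ with $b^{K_0}\Gamma\le\frac12$ and $\chi K_1\ge(K_0+2)\log\Gamma$. Let $\ell=\lfloor L/K_2\rfloor$, where $K_2$ is a large constant, and put
$$m=K_0\ell,\qquad \ell'=K_1\ell,\qquad m'=K_0\ell'.$$
A marginal orbit $(x_j)_{j\in\mathbb Z}$ has a vertical variation $\xi^*$ with $\xi^*_{j+n}=\lambda\xi^*_j$. Place time $0$ at a maximum of $|\lambda|^{-j/n}|\xi^*_j|$, and normalize $|\xi^*_0|=1$. Then $|\xi^*_j|\le1$ for $j\le0$, and $|\xi^*_j|\le2$ for $0\le j\le n$.

Consider the segment on $[-m',n-m']$. By Lemma \ref{idle} we may assume that it has no $\ell$-idle and no $\ell'$-idle time. We show that $x_{-m'}$ is regular.

\smallskip
{\it Step 1. The fold uses up the parameter.} Let $\xi$ be a vertical variation bounded by $1$ on $[-m',0]$. By \eqref{wedge}, $\xi_0$ is within $b^{m'}$ of a multiple $\alpha\xi^*_0$ with $|\alpha|\le1$. So $\xi$ is bounded by $2+b^{m'}\Gamma^{\ell'}\le3$ on $[0,\ell']$.

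Since $0$ is not $\ell'$-idle, some variation $\zeta=(\tau,\cdot)$ is bounded by $1$ on $[-m',0]$ and exceeds $e^{\chi\ell'}$ somewhere in $[0,\ell']$. Let $\zeta'=(\tau',\cdot)$ be any variation bounded by $1$ on $[-m',\ell']$. Then $\tau'\zeta-\tau\zeta'$ is vertical and bounded by $2$ on $[-m',0]$, hence by $6$ on $[0,\ell']$. Therefore
\begin{equation}\label{tau}
|\tau'|\le7e^{-\chi\ell'}\le\Gamma^{-m}.
\end{equation}

{\it Step 2. Later growth is vertical.} Let $\ell'\le j\le n-m'-\ell$. Since $j$ is not $\ell$-idle, some variation $\zeta'$ is bounded by $1$ on $[-m',j]$ and exceeds $e^{\chi\ell}$ in $[j,j+\ell]$. Subtract from it the variation which equals $(\tau',0)$ at time $j$. By \eqref{tau} we obtain a vertical variation $\xi^{(j)}$ which is bounded by $2$ on $[j-m,j]$ and exceeds $e^{\chi\ell}-1$ in $[j,j+\ell]$.

Call $j$ a {\it record} of a vertical variation $\nu\neq0$ if $|\nu_i|\le|\nu_j|$ for $j-m\le i\le j$. Normalize $|\nu_j|=1$. By \eqref{wedge}, $\xi^{(j)}_j$ is then within $2b^m$ of $\alpha\nu_j$ with $|\alpha|\le2$. Hence
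$$\max_{[j,j+\ell]}|\nu|\ge\tfrac12\big(e^{\chi\ell}-1-2b^m\Gamma^\ell\big)\ge e^{\kappa\ell}.$$
The time at which this maximum is attained is again a record.

\smallskip
{\it Step 3.} Take $\nu=\xi^{(\ell')}$. The time of its maximum on $[\ell',\ell'+\ell]$ is a record. Step 2 gives a chain of records, which continues until it passes $n-m'-\ell$. Consecutive records are at most $\ell$ apart, and $|\nu|$ is multiplied by at least $e^{\kappa\ell}$ between them. Every time in $[-m',n-m']$ is within $m'+\ell'+\ell$ of the chain. This gives \eqref{reg}, provided that $K_2$ is so large that $(\Gamma e^\kappa)^{2(m'+\ell'+\ell)}\le e^L$.
\end{proof}

\section{Recurrence}\label{recurrence}

Let $K\ge3$ be an integer, assume $\mu<1/(3K)$, and put $I=[-KL,KL]$.

\begin{defn}
Given $\rho_0<1/e$, a time $j\in[0,L)$ is {\it isolated} for a periodic point $x_0$ if
\begin{equation}\label{iso}
\sum_{i\in I\smallsetminus\{j\},\ |x_i-x_j|<\rho_0}\log\frac1{|x_i-x_j|}\le2L .
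\end{equation}
\end{defn}

\begin{prop}\label{rec}
There is $\rho_0=\rho_0(K)$, independent of $\mu$, $\om$ and $J$, such that the points of period $n$ without an isolated time have entropy at most $h-h_0\mu/4$.
\end{prop}

\begin{proof}
Let $\gamma=h_0/(100K)$ and $\bar\eps=\eps_\gamma/5$. By Lemma \ref{charts} there is $C_1$ such that the segments of length $l$ are covered by $C_1e^{(h+\gamma)l}$ $\bar\eps$-tubes, and those $5\bar\eps$-close to a given sequence by $C_1e^{\gamma l}$ of them. Let $A=1+\log\Gamma$, let $l_0$ be large in terms of these constants, and put $k_0=\lceil Al_0\rceil$ and $\rho_0=e^{-k_0}$.

Suppose that there is no isolated time. Then either the terms $i<j$ of \eqref{iso} add up to more than $L$ for at least half of the $j\in[0,L)$, or the same is true of the terms $i>j$. We treat the first case. The second is the same with time reversed, since $F_t$ is bi-Lipschitz.

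\smallskip
{\it Repeats.} For such a $j$, let $n_k$ be the number of $i\in I$, $i<j$, with $|x_i-x_j|<e^{-k}$. Then $L<(k_0+1)n_{k_0}+\sum_{k>k_0}n_k$, so $n_k>L/k^2$ for some $k\ge k_0$. Put $l=\min\{\lfloor k/A\rfloor,L\}\ge l_0$. There are at least $L/(2Al)^2$ times $i\in I$, $i<j$, with
\begin{equation}\label{repeat}
|x_{i+s}-x_{j+s}|\le e^{-l},\qquad 0\le s<l .
\end{equation}
Call $[j,j+l)$ a {\it repeat}. Working from left to right, select disjoint repeats in $[0,2L)$ which cover all these $j$. Their total length is at least $L/2$. There are at most $2L/l_0$ of them, so for large $l_0$ there are at most $e^{\gamma L}$ possibilities for their positions. Fix one possibility.

\smallskip
{\it Covering.} We determine the segment on $I$ up to $\bar\eps$, from left to right. An interval of length $l$ outside the repeats costs a factor $C_1e^{(h+\gamma)l}$. Let $[j,j+l)$ be a repeat, and suppose that we know $\bar\eps$-approximations of $t$ and of the earlier points; call the latter $\tilde x_i$. For $i<j$ let $w_i$ be the word of length $l$ obtained by repeating $\tilde x_i,\dots,\tilde x_{j-1}$ periodically. If $i$ satisfies \eqref{repeat}, then $(x_j,\dots,x_{j+l-1})$ is within $\bar\eps+le^{-l}\le2\bar\eps$ of $w_i$.

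So this word is $2\bar\eps$-close to $w_i$ for at least $L/(2Al)^2$ of the at most $3KL$ indices $i$. Two such words which are more than $4\bar\eps$ apart use disjoint sets of indices. Hence all of them lie in $12KA^2l^2$ balls of radius $4\bar\eps$, and the repeat costs at most $12KA^2l^2C_1e^{\gamma l}$. For large $l_0$ this is at most $e^{2\gamma l}/C_1$.

Altogether we need $O(e^{h|I|-h_0L/2+3\gamma|I|})$ $\bar\eps$-tubes on $I$. By Lemma \ref{charts}(a), passing to any smaller fixed diameter costs $O(e^{\gamma|I|})$. We have $4\gamma|I|<h_0L/4$. Finally, the rest of the period costs $e^{h(n-|I|)+o(n)}$ by Lemma \ref{charts}(b).
\end{proof}

\section{Windows}\label{windows}

From now on $C$ denotes constants which depend only on $F$, $a$ and $h_0$. Powers of $n$ are absorbed into $e^{CL}$, and $\mu$ is so small that $CL<\kappa n/2$.

\subsection{Cutting the orbit}
Fix a regular periodic orbit $(t^*,x^*_j)$ of $F^{\om^*}$, called the {\it reference}. Let $\nu$ be as in \eqref{reg}. Put $e=\nu_0/|\nu_0|$, let $\pi$ be the orthogonal projection onto $e^\perp$, and let $\phi=\langle\,\cdot\,,\nu_n/|\nu_n|\rangle$. These are extended complex linearly.

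\begin{lem}\label{cross}
Let $\rho=e^{-C_0L}$ with a large constant $C_0$. Let $u$, $y\in e^\perp\otimes\C$ and $t$ be complex, let $G$ be holomorphic on $\UU$, and assume that $|u|,|y|,|t-t^*|,\|G-F^{\om^*}\|<\rho$. Then $G_t$ has a unique orbit $X_0,\dots,X_n$ within $\rho^{2/3}$ of the reference with
$$\pi(X_0-x^*_0)=y,\qquad\phi(X_n-x^*_n)=u .$$
It is holomorphic in the data, and its distance from the reference is at most $e^{CL}$ times their size. The linear problem
$$\xi_j=DG_t(X_{j-1})\xi_{j-1}+v_j\quad(1\le j\le n),\qquad\pi\xi_0=v_0,\quad\phi\xi_n=v_{n+1},$$
has a unique solution, and
\begin{equation}\label{green}
|\xi_j|\le e^{CL}\sum_ie^{-\kappa|i-j|}|v_i| .
\end{equation}
Here $C$ does not depend on $C_0$.
\end{lem}

\begin{proof}
First consider the linear problem along the reference. Split $\xi_j$ into its components along $\nu_j$ and orthogonal to $\nu_j$. The system is triangular. By \eqref{wedge} and \eqref{reg}, the action on the orthogonal component from time $i$ to time $j\ge i$ has norm at most $e^{L-\kappa(j-i)}$. By \eqref{reg}, the same bound holds for the inverse of the action along $\nu$. Solve for the orthogonal component forward from time $0$, and then for the other one backward from time $n$. This gives \eqref{green}.

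If the matrices are changed by $O(\rho^{2/3})$, the Neumann series for the new inverse obeys \eqref{green} too, since each term gains a factor $ne^{CL}\rho^{2/3}$. The statements about $X_j$ now follow from the contraction principle in the supremum norm.
\end{proof}

By \eqref{green}, $\|\di_yX_n\|\le e^{CL-\kappa n}$. So if $|u|,|t-t^*|,\|G-F^{\om^*}\|<\rho^2$, the equation $y=\pi(X_n-x^*_0)$ has a unique solution $y$. Let $\bar x_j(u,t)$ be the resulting orbit. Its ends differ by a multiple of $e$:
$$\bar x_n-\bar x_0=\Delta(u,t)\,e .$$
The function $\Delta$ is holomorphic in $(u,t,G)$. Its derivative with respect to $G$, in the direction of a vector field $v$, has the form
\begin{equation}\label{var}
\dot\Delta(u,t)=\sum_{j=0}^{n-1}\eta_{j+1}(u,t)\cdot v(t,\bar x_j(u,t)),
\end{equation}
where the covector $\eta_j$ is the response of $\Delta$ to the term $v_j$ in the linear problem. It is holomorphic, and
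\begin{equation}\label{eta}
\Gamma^{-j}\le|\eta_j|\le e^{CL-\kappa\min\{j,\,n-j\}}.
\end{equation}
The upper bound is \eqref{green}, since readjusting $y$ costs only a factor $e^{CL}$. For the lower bound, take $v_j=DG^j_t(\bar x_0)e$. The response is $\xi_i=-DG^i_t(\bar x_0)e$ for $i<j$ and $\xi_i=0$ for $i\ge j$, so $\eta_j\cdot v_j=1$. Below we use Cauchy's estimates freely, and $C$ may depend on $C_0$.

\subsection{Rescaling}
Call a marginal orbit {\it good} if the following holds with $\eps=e^{-L}$. The return map has the form \eqref{window}; the marginal point is within $\eps$ of
$$c=\lambda/2-\lambda^2/4,\qquad\bx=\by=\lambda/2,\qquad\bw=0;$$
and all segments of length $n$ which start in the polydisk are within $\eps$ of its segment. A good flip is $e^{-L}$-universal.

\begin{prop}\label{rescale}
Let $(t_0,x_j)$ be a marginal orbit of $G=F^\om$, where $G$, $t_0$ and the $x_j$ are within $\rho^3$ of the reference. Then $x_j=\bar x_j(u_0,t_0)$ for some $|u_0|\le\rho^3$, and at $(u_0,t_0)$
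$$\Delta=0,\qquad|\di_u\Delta|\le e^{CL-\kappa n}.$$
If moreover $|\di_t\Delta|,|\di_u^2\Delta|\ge e^{-N}$ there, with $L\le N\le\kappa n/C$, then the orbit is good.
\end{prop}

\begin{proof}
The uniqueness in Lemma \ref{cross} gives $x_j=\bar x_j(u_0,t_0)$ and $\Delta=0$. Translate $u$, $y$, $t$ and the space so that the marginal point $x_0=x_n$ corresponds to the origin in all of them. Then $\phi X_n=u$ and $X_0=y+U(u,y,t)e$ for a scalar function $U$.

\smallskip
{\it The long passage.} Let $\Lambda(u,y,t)=\phi(DG_t^n(X_0)e)$. Differentiating $\phi X_n=u$ gives $\di_uU=1/\Lambda$. By \eqref{green},
$$e^{\kappa n-CL}\le|\Lambda|\le\Gamma^n .$$
So $\log|\Lambda|$ is a pluriharmonic function of size $O(n)$, and the gradient of $\log\Lambda$ near the origin is at most $e^{CL}$.

For a unit vector $y'$, the vector $\xi=\di_yX_n\,y'$ lies in $\ker\phi$. By the contraction of areas, $|\xi\wedge DG^n_te|\le e^{CL}b^n$. Contracting this bivector with $\phi$ gives
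\begin{equation}\label{thin}
\|\di_yX_n\|\le e^{CL}b^n/|\Lambda| .
\end{equation}

{\it The return map.} Write the points near the origin as $p=X_n(u,0,t)+w$ with $w\in\ker\phi$. Put
$$D(u,w,t)=\langle p,e\rangle-U(0,\pi p,t).$$
If $u'$ solves the first of the equations
\begin{equation}\label{return}
\begin{aligned}
U(u',\pi p,t)-U(0,\pi p,t)&=D(u,w,t),\\
w'&=X_n(u',\pi p,t)-X_n(u',0,t),
\end{aligned}
\end{equation}
then $p=X_0(u',\pi p,t)$, and $G^n_t(p)$ has the coordinates $(u',w')$. Since $\di_yX_n$ and $\di_uU$ are $O(e^{CL-\kappa n})$,
\begin{equation}\label{DDelta}
D(u,0,t)=\Delta(u,t)+O(e^{CL-\kappa n})
\end{equation}
for $|u|,|t|<\rho^3$. The same estimate holds for the first two derivatives at the origin.

Let $\Lambda_0=\Lambda(0,0,0)$, and let $P=\di_tD$, $Q=\frac12\di_u^2D$ and $R=\di_wD$ at the origin. Linearize \eqref{return} there. By \eqref{thin}, the eigenvector $(u,w)$ for $\lambda$ satisfies $|w|\le e^{CL}b^n|u|/|\Lambda_0|$. The first equation then gives
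\begin{equation}\label{mult}
\Lambda_0\,\di_uD=\lambda+O(e^{CL}b^n).
\end{equation}
With \eqref{DDelta} this proves the bound for $\di_u\Delta$.

As a function of $p$, $D$ has derivative $1$ in the direction $e$. Write $e=\phi(e)\di_uX_n+w_e$, where $w_e\in\ker\phi$ and $|w_e|\le e^{CL}$. Then $1=\phi(e)\di_uD+Rw_e$. Hence $|R|\ge e^{-CL}$.

\smallskip
{\it The scales.} By hypothesis and \eqref{DDelta}, $|P|,|Q|\ge e^{-N}/3$. Put $s=1/(Q\Lambda_0)$, so that $|s|\le e^{CN-\kappa n}$. Substitute
$$u=sX,\qquad t=\frac{Qs^2}{P}\,c,\qquad w=\frac{Qs^2}{|R|}\,W,$$
using an orthonormal basis of $\ker\phi$ in which $Rw=Qs^2W_1$. Let $|X|,|W|,|c|\le e^{5L}$. Then $|\pi p|\le e^{CN}|s|$. By Taylor's formula and \eqref{mult},
$$\frac{D}{Qs^2}=X^2+\lambda X+c+W_1+O(e^{CN-\kappa n}).$$
For $u'=sX'$ with $|X'|\le e^{11L}$, the left side of the first equation in \eqref{return} is $Qs^2X'(1+O(e^{CN-\kappa n}))$. By Rouch\'e's theorem that equation has a unique solution in this disk. By \eqref{thin}, $|w'|\le e^{CN}b^n|Qs^2|$. After translating $X$ by $\lambda/2$ and $c$ by $\lambda/2-\lambda^2/4$, the return map becomes
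$$X'=X^2+c+W_1+O(e^{CN-\kappa n}),\qquad W'=O(e^{CN-\kappa n}).$$

Finally take $(\bx,\by,\bw)=(X',X,W_2,\dots,W_{d-1})$ as coordinates. This change is $O(e^{CN-\kappa n})$-close to a quadratic automorphism. So it is invertible over the polydisk of radius $4e^{2L}$ when $|c|<e^L$. In these coordinates the second component of the return map is exactly $\bx$, and we obtain \eqref{window} with errors $O(e^{CN-\kappa n})\le e^{-L}$. By Lemma \ref{cross}, the segments starting in the polydisk stay within $e^{CN}|s|\le e^{-L}$ of the marginal one.
\end{proof}

\section{Nondegeneracy}\label{nondeg}

The next lemma fixes $K$, and with it $\rho_0=\rho_0(K)$ and the meaning of ``isolated''.

\begin{lem}\label{onto}
There are constants $K$ and $C'$, independent of $\mu$, with the following property. If the marginal point in Proposition \ref{rescale} has an isolated time, then the derivative of
$$\mathcal J=(\Delta,\ \di_u\Delta,\ \di_u^2\Delta,\ \di_t\Delta)(u_0,t_0)$$
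with respect to the $\om_\alpha$, $|\alpha|\le C'L$, has a right inverse of norm at most $e^{C'L}$.
\end{lem}

\begin{proof}
In this proof $C$ does not depend on $K$ or on $K'$ below. Let $j$ be the isolated time. Call $i\in I\smallsetminus\{j\}$ {\it near} if $|x_i-x_j|<\rho_0$. By \eqref{iso} there are at most $2L$ near times. Let $R_0=1+2\operatorname{diam}B$ and
$$\Pi(x)=\Big(1-\frac{|x-x_j|^2}{R_0^2}\Big)^{K'L}\prod_{i\ \rm near}\frac{|x-x_i|^4}{|x_j-x_i|^4}.$$
This polynomial equals $1$ at $x_j$, and its $2$-jet vanishes at the near points. By \eqref{iso}, its $C^2$ norm on $B$ is at most $e^{CL}$. If the integer $K'$ is large in terms of $K$ and $\rho_0$, its $2$-jet at the remaining points $x_i$, $i\in I\smallsetminus\{j\}$, is at most $e^{CL-\kappa KL}$.

By \eqref{eta} there is a unit vector $e'$ with $|\eta_{j+1}\cdot e'|\ge\Gamma^{-L}$ at $(u_0,t_0)$. Also $\di_u\bar x_0=\di_u\bar x_n-\di_u\Delta\,e$ and $\phi(\di_u\bar x_n)=1$. Hence $|\di_u\bar x_0|\ge\frac12$ and $|\di_u\bar x_j|\ge\Gamma^{-L}/2$. Let $f$ be an affine function with unit gradient such that $f(x_j)=0$ and $|\di_u(f\circ\bar x_j)|=|\di_u\bar x_j|$. Consider the four vector fields
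$$v=g\,\Pi\,e',\qquad g\in\{1,\ f,\ f^2,\ t-t_0\},$$
and the $4\times4$ matrix of their effects on $\mathcal J$, computed from \eqref{var}.

The $j$-th term of \eqref{var} contributes a triangular matrix. Its entries are at most $e^{CL}$ and its diagonal entries are at least $e^{-CL}$ in modulus, so its inverse has norm at most $e^{CL}$. The other terms contribute at most $e^{CL-\kappa KL}$. For the times in $I$ modulo $n$ this follows from the properties of $\Pi$, and for the rest from \eqref{eta} and Cauchy's estimates. So for a large constant $K$ the full matrix has an inverse of norm at most $e^{CL}$.

The four fields are polynomials of degree $O(L)$ with coefficients $e^{O(L)}$, where now the constants depend on $K'$. Dividing their coefficients by $a^{|\alpha|+1}$ gives the lemma.
\end{proof}

Call a marginal point a {\it candidate} if it is regular and has an isolated time.

\begin{prop}\label{random}
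Let $\mu$ be small in terms of $F$, $a$ and $h_0$, and fix $J$. For almost every $\om$, the candidates with $t\in J$ whose orbits are not good have entropy at most $h(\om,J)-\mu$.
\end{prop}

\begin{proof}
Divide $\Omega$ into finitely many cells, with sides at least $\rho^5/C$, on each of which $F^\om$ varies by at most $\rho^5$ on $\UU$. This is possible because \eqref{brick} converges geometrically. Fix a cell $\CC$ and a point $\om_0\in\CC$, and put $h_\CC=h(\om_0,J)$.

Consider all candidates of all $F^\om$, $\om\in\CC$, with $t\in J$. Apply Lemma \ref{cross} with one of them as the reference, $G=F^{\om_0}$ and $u=y=0$. It shows that the candidate is within $\rho^4/3$ of a segment of $F^{\om_0}$ with the same parameter. By Lemma \ref{charts}(b) with $\gamma=\mu$, the candidates can therefore be divided into at most $e^{h_\CC n+CL}$ classes of diameter at most $\rho^4$.

In each class choose one reference. This defines one function $\Delta(u,t,\om)$ for the class, for all $\om\in\CC$. Let $L\le N\le\kappa n/C$, with $C$ so large that Proposition \ref{rescale} applies and $e^{CL-\kappa n}\le e^{-N}$ in its first conclusion. Suppose that the class contains a candidate of $F^\om$ which is not good. Then one of the maps
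$$(\Delta,\ \di_u\Delta,\ \di_u^2\Delta),\qquad(\Delta,\ \di_u\Delta,\ \di_t\Delta)$$
has norm at most $2e^{-N}$ at some real point with $|u|,|t-t^*|\le\rho^3$. At this point Lemma \ref{onto} applies. These are three equations in two unknowns. By Lemma \ref{small} the event has probability at most $e^{O(L)-N}$ in $\CC$.

So the expected number of classes for which it occurs is at most $e^{h_\CC n+C''L-N}$, where $C''$ does not depend on $\mu$. Put $N=(C''+2)L$, and choose $\mu$ so small that this $N$ is admissible. By Markov's inequality, the number of such classes exceeds $e^{h_\CC n-L}$ with probability at most $e^{-L}$, in every cell. By the Borel--Cantelli lemma, this happens only for finitely many $n$, almost surely. Finally $h_\CC=h(\om,J)+o(1)$, since the entropy is uniformly continuous.
\end{proof}

\section{Counting}\label{counting}

Call a fixed point of $F_t^n$ {\it robust} if it has an eigenvalue $\lambda\le-1$ or $\lambda\ge2$. Then $|\det(DF^n_t-\mathrm{id})|\ge(1-b)^{d-1}$. By the inverse function theorem, a robust point is at distance at least $e^{-Cn}$ from every other fixed point of $F^n_t$. In particular the points of a marginal orbit are $e^{-Cn}$-separated.

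\begin{prop}\label{count}
For almost every $\om$ there are finitely many marginal points of each period. Moreover, for every $\gamma>0$ and all large $n$, an $e^{-\gamma n}$-tube contains at most $n^{O_\gamma(1)}$ marginal points of period $n$. The same bound holds for the robust fixed points of $F_t^n$ at any one parameter $t$.
\end{prop}

\begin{proof}
Fix $\lambda\in\{-1,2\}$, write $H(t,x)=F_t^n(x)$, and put
$$E_1=H-x,\qquad E_2=\det(\lambda-D_xH),\qquad E_3=\det D_{(t,x)}(E_1,E_2).$$

{\it Marginal points are nondegenerate.} Let $(t_0,x_0)$ be marginal. Perturb $F$ by the vector field
$$v=g(t,x)\prod_{i=0}^{n-2}\frac{|x-x_i|^4}{|x_{n-1}-x_i|^4},$$
where $g$ is a polynomial map of degree $2$. The first variation of $H$ has the same $2$-jet at $(t_0,x_0)$ as $v\circ\hat F^{n-1}$. So any $2$-jet of norm $e^{Cn}$ is realized by a field $v$ of degree $O(n)$ with coefficients at most $e^{Cn^2}$.

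Let $\mathcal P$ be the spectral projection of $D_xH$ for $\lambda$. It has norm at most $e^{Cn}$. Let $\omega_\lambda$ be the product of $\lambda-\lambda'$ over the other eigenvalues $\lambda'$, so that $|\omega_\lambda|\ge(1-b)^{d-1}$. Constant jets move $E_1$ arbitrarily. The jet $\mathcal P(x-x_0)$ leaves $E_1$ fixed and moves $E_2$ at the rate $-\omega_\lambda$. The jet $(t-t_0)\mathcal P(x-x_0)$ leaves $E_1$ and $E_2$ fixed, and moves $E_3$ at the rate $\pm\omega_\lambda\det(D_xH-\mathrm{id})$.

Hence Lemma \ref{small} applies to $(E_1,E_2,E_3)$ with $Z=T\times B$ and $A=e^{Cn^2}$. The probability that some marginal point of period $n$ has $|E_3|\le s$ is at most $e^{Cn^2}s$. So almost surely all marginal points are isolated solutions of $E_1=E_2=0$. Those of period $n$ form a compact set, because their orbits are uniformly separated, and thus a finite set. By the Borel--Cantelli lemma, $|E_3|\ge e^{-n^3}$ at all of them when $n$ is large.

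\smallskip
{\it B\'ezout's bound.} Fix an $e^{-\gamma n}$-tube and a segment in it. Divide $[0,n]$ into $q=q(\gamma)$ short intervals. The corresponding iterates $H_0,\dots,H_{q-1}$ are holomorphic and bounded on the complex balls of radius $4e^{-\gamma n}$ about the corresponding points of the segment. The marginal points in the tube solve the system
$$H_i(t,y_i)=y_{i+1}\quad(i\in\mathbb Z/q),\qquad\det\big(\lambda-DH_{q-1}(t,y_{q-1})\cdots DH_0(t,y_0)\big)=0$$
of $qd+1$ equations in $qd+1$ unknowns. Its $C^2$ norm on the smaller balls is $e^{O(n)}$, and its Jacobian at a solution is $\pm E_3$.

Replace the $H_i$ by their Taylor polynomials of degree $n^4$. This changes the system by $e^{O(n)}2^{-n^4}$ in the $C^1$ norm. By the inverse function theorem, distinct marginal points give distinct nondegenerate solutions of the polynomial system. By B\'ezout's theorem there are at most $(qdn^4)^{qd+1}$ of these.

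For robust points at one parameter, omit the unknown $t$ and the last equation. The Jacobian is then $\pm\det(D_xH-\mathrm{id})$, which is bounded away from zero.
\end{proof}

Thus, almost surely, a set of marginal points which has entropy at most $g$ contains at most $e^{gn+o(n)}$ points of period $n$. Likewise $F_t^n$ has at most $e^{h_{\rm top}(F_t)n+o(n)}$ robust fixed points.

\section{Probabilistic Universality}\label{final}

For each $h_0\in\{1,\frac12,\frac13,\dots\}$ fix $\mu$ so small that Propositions \ref{onefold}, \ref{rec} and \ref{random} hold. Take $\om$ which satisfies Proposition \ref{count}, and Proposition \ref{random} for all these $h_0$ and all intervals with rational endpoints. Almost every $\om$ does. Let $J$ be an interval on which the entropy is not constant. Put $h=h(\om,J)>0$, and choose $h_0\le h$.

\begin{prop}\label{few}
Over $J$ there are at most $e^{hn+o(n)}$ marginal orbits of period $n$. There is $\beta>0$ such that, for large $n$, at most $e^{(h-\beta)n}$ of them are not good.
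\end{prop}

\begin{proof}
The first bound follows from Lemma \ref{charts}(b) and Proposition \ref{count}. Let $J'\supset J$ have rational endpoints. A marginal orbit which is not good contains a point of the exceptional sets of Proposition \ref{onefold}, or a regular point without an isolated time, or a candidate. By Propositions \ref{onefold}, \ref{rec} and \ref{random}, these points have entropy at most $h(\om,J')-3\beta$, where $\beta>0$ does not depend on $J'$. By continuity we can choose $J'$ with $h(\om,J')<h+\beta$. Now apply Proposition \ref{count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Proposition \ref{few} gives the upper bound. For the lower bound, choose an interior point $t_0$ of $J$ with $h_{\rm top}(F_{t_0})<h$. Let $0<\gamma<\min\{\beta,\ h-h_{\rm top}(F_{t_0})\}$. At some interior point $t_1$ of $J$ there is a horseshoe of entropy greater than $h-\gamma$. For some $p$ and all large multiples $n$ of $p$, it contains at least $e^{(h-\gamma)n}$ orbits of least period $n$. Each of them has an eigenvalue of modulus greater than $2$.

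Continue these orbits from $t_1$ towards $t_0$. The continuation exists and is unique as long as the orbit is robust. By the separation of robust points, the least period remains $n$ and distinct orbits remain distinct. So each orbit either reaches $t_0$ as a robust orbit, or stops when it first becomes marginal. Distinct orbits stop at distinct marginal orbits.

At most $e^{h_{\rm top}(F_{t_0})n+o(n)}$ orbits reach $t_0$. By Proposition \ref{few}, at least $\frac12e^{(h-\gamma)n}$ of them therefore stop at good marginal orbits. Those with $\lambda=-1$ are flips.

If $\lambda=2$, then by the implicit function theorem the family \eqref{window} has a real fixed point with eigenvalue $-1$ near $c=-\frac34$. This is a flip whose period divides $n$. Its segment is within $e^{-L}$ of that of the marginal point, so its parameter lies in $J$. By Proposition \ref{count}, each flip arises in this way at most $n^{O(1)}$ times.

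Hence there are at least $e^{(h-\gamma)n-o(n)}$ flips of period at most $n$. This holds for all large multiples $n$ of $p$, and so for all large $n$. Finally let $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{growth} there are $e^{hn+o(n)}$ flips of period at most $n$. At most $e^{hn/2+o(n)}$ of them have period at most $n/2$. Among the others, by Proposition \ref{few}, all but $ne^{(h-\beta)n}$ are good, where we may assume $\beta<h$. These good flips are $e^{1-\mu n/2}$-universal. The theorem follows with any $\theta<1$ larger than $e^{-h/2}$, $e^{-\beta}$ and $e^{-\mu/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cascades}]
For large $n$ we have $\theta^n\le\eps_*$, so \S\ref{local} applies to every $\theta^n$-universal flip. The change of parameter is affine and does not affect the rate of convergence. For $d=2$ the attractor consists of finitely many analytic images of the Cantor attractor of a strongly dissipative infinitely renormalizable H\'enon-like map. Its probabilistic universality, its probabilistic rigidity and the dimension of its measure are given by Theorems 1.1, 1.2 and 1.4 of \cite{LM}.
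\end{proof}

\section*{Appendix: Open Problems}

\noindent\underline{Problem I:} Is the H\'enon family itself probabilistically universal, for every Jacobian of modulus in $(0,1)$? Sections \ref{regular}--\ref{windows} apply to every family. Randomness is used only to exclude degenerate folds in Proposition \ref{random} and clusters of flips in Proposition \ref{count}.

\medskip
\noindent\underline{Problem II:} Is the first transition to positive entropy universal in almost every family? By Theorem \ref{main}, applied to small intervals, the transition parameter is a limit of universal flips. Counting by entropy says nothing about the map at that parameter.

\section*{Nomenclature}
\begin{itemize}
\item[$b,\Gamma$] bounds for the contraction of areas and for the derivatives, \S3
\item[$h(\om,J)$] maximal entropy over $J$, \S3
\item[$\chi,\kappa$] rates of expansion, \S\ref{regular}
\item[$L,N$] time scales, $L=\lfloor\mu n\rfloor$, \S\ref{regular} and \S\ref{nondeg}
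\item[$I,\rho_0$] range and distance in the definition of an isolated time, \S\ref{recurrence}
\item[$\rho$] in \S\S\ref{windows}--\ref{nondeg}, the radius $e^{-C_0L}$
\item[$\Delta,\eta_j$] gap function and its responses, \S\ref{windows}
\end{itemize}

\end{document}
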